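\documentclass[a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\XX}{\mathsf{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\As}[1]{\textbf{(#1)}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{\textsf{Infinite-dimensional stochastic differential equations\\ without tail $\sigma$-fields}}
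\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove strong existence and path-by-path uniqueness for interacting Brownian motions whose pair potential decays polynomially. Uniqueness holds among all solutions, adapted or not, in which the speed of the particles grows sublinearly with their distance from the origin. None of the five hypotheses of the general theorem of Osada and Tanemura is assumed. The result covers smooth superstable potentials, the Lennard-Jones potential, and the Riesz potentials $|x|^{-s}$ with $s(s-d)>2d$, for almost every initial configuration under any tempered Gibbs measure. For smooth potentials and $d\le4$ it covers every initial configuration in an explicit set.

We also show that a condition of a new kind is unavoidable. We construct a reversible gradient system that satisfies all five hypotheses and has two different strong solutions with the same data. The general theorem is therefore false as stated.

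\noindent\textbf{keywords}: interacting Brownian motions; infinite-dimensional stochastic differential equations; strong solutions; path-by-path uniqueness
\end{abstract}

\section{Introduction.}\label{s:1}
Brownian particles in $\R^d$ with pair potential $\Psi$ and inverse temperature $\beta>0$ obey the infinite-dimensional stochastic differential equation (ISDE)
\begin{equation}\label{isde}
dX^i_t=dB^i_t-\frac\beta2\sum_{j\ne i}\nabla\Psi(X^i_t-X^j_t)\,dt\qquad(i\in\N).
\end{equation}
We write $\X=(X^i)$, $\B=(B^i)$, and $\XX_t=\sum_i\delta_{X^i_t}$ for the unlabeled configuration.

Lang \cite{La}, Shiga \cite{Sh}, Fritz \cite{Fr} and Tanemura \cite{T1} solved such equations for interactions of finite range or exponential decay. For long-range interactions Osada \cite{O} obtained weak solutions; see \cite{SO} for a recent generalization. The known passage from these to strong solutions is the theorem of Osada and Tanemura \cite{OT}. It involves a random point field $\mu$ and five conditions.
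\begin{itemize}
\item[] \As{TT} $\mu$ is trivial on the tail $\sigma$-field of the configuration space.
\item[] \As{AC} For each $t>0$ the law of $\XX_t$ is absolutely continuous with respect to $\mu$.
\item[] \As{IFC} For each $m$, the equation for the first $m$ particles, with the paths of the others as input, has a unique strong solution.
\item[] \As{SIN} $\XX$ is continuous, and has infinitely many particles which never collide, explode, or enter from infinity.
\item[] \As{NBJ} Only finitely many particles visit a bounded set in bounded time.
\end{itemize}
Theorem 3.1 of \cite{OT} and its corollaries assert the following, for general coefficients. If $\mu$ satisfies \As{TT} and a weak solution satisfies the other four conditions, then for almost every starting point this solution is strong and is the only one satisfying those four conditions. The scheme was developed further in \cite{KOT}, and it underlies the results for hard balls \cite{T2} and for Coulomb gases \cite{OO}.

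We replace the five conditions by one growth condition on paths. We call a solution \emph{sub-ballistic} if, roughly, the particles starting at distance $R$ move with speed at most $R^\theta$ for some $\theta<1$ (Definition \ref{d:SB}). This condition refers neither to a measure nor to a filtration. Theorem \ref{t:1} is a general criterion for uniqueness in this class, and we verify it in the following examples.

\smallskip\noindent\textbf{Lennard-Jones 6-12 potential:}
Let $d=3$ and $\Psi(x)=|x|^{-12}-|x|^{-6}$. Let $\mu$ be a tempered Gibbs measure at any temperature and activity. For $\mu$-a.e.\ initial configuration and almost every Brownian path there is exactly one sub-ballistic solution, and it is strong (Theorem \ref{t:2}).

\smallskip\noindent\textbf{Riesz potentials:}
The same holds for $d\ge2$ and $\Psi(x)=|x|^{-s}$ with $s(s-d)>2d$, in particular for all $s\ge d+2$.

\smallskip\noindent\textbf{Smooth superstable potentials of polynomial decay:}
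The same holds for all $d\ge2$. For $d\le4$ it holds for \emph{every} initial configuration with logarithmic density fluctuations, such as a lattice (Theorem \ref{t:3}).

\smallskip
One might hope instead to delete some of the five conditions from the theorem of \cite{OT}. This is impossible, because even together they imply neither uniqueness nor that a solution is strong (Theorem \ref{t:4}). Accordingly we use only the weak solutions of \cite{O,OT}, and none of the tail theorems.

The uniqueness proof has two steps. In the first we compare a well-behaved solution $\X$ with an arbitrary sub-ballistic one. The region where they differ appreciably is bounded by a front, and we show that this front cannot come in from infinity. Ahead of the front the difference is dominated by a linear equation of parabolic Anderson type \cite{CM}, whose potential measures close encounters in $\X$ alone. In the second step we bound exponential moments of this potential in equilibrium. We do so by applying the forward--backward martingales of Lyons and Zheng \cite{LZ} to a vector field that expands the configuration around its most compressed point. Its sign comes from convexity, as in virial and Morawetz estimates \cite{Mo}.

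Uniqueness classes defined by growth bounds go back to Lanford \cite{Lf}, and uniqueness for a fixed Brownian path to Davie \cite{Da}. The closest result to Theorem \ref{t:3} is that of Fritz \cite{Fr}, for smooth potentials of finite range and $d\le4$. Our a priori bound there adapts the local energy method of \cite{FD,Fr}. For the logarithmic potential on the line, Tsai \cite{Ts} and Assiotis and Li \cite{AL} treat explicit initial data by a monotonicity that is special to one dimension. We do not treat logarithmic or Coulomb potentials; Remark \ref{r:open} lists what is left open.

Section \ref{s:2} contains notation and two quoted results, and Section \ref{s:3} the four theorems. They are proved in Sections \ref{s:4}--\ref{s:7}, one in each. Section \ref{s:7} can be read independently of the others.

\section{Preliminary: potentials, Gibbs measures and weak solutions.}\label{s:2}
We write $f\lesssim g$ for $f\le Cg$. The constants $c,C>0$ may change from line to line. Put $\jp x=(1+|x|^2)^{1/2}$, and let $S(z,\rho)$ be the closed ball with center $z$ and radius $\rho$, with $S_R=S(0,R)$. The parameter $R$ is an integer and $\ell=\log R$. The letter $Q$ denotes a cube $y+[0,1)^d$ with $y\in\Z^d$, identified with $y$ in expressions such as $\jp{Q-Q'}$. For a configuration $(y_i)$, $N_Q$ is the number of points in $Q$, and $r_{ij}=|y_i-y_j|$.

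\smallskip\noindent\As{P1} $\Psi$ is even and smooth off the origin. For some $a,r_0\in(0,1]$,
\[
|\Psi(x)|+|x||\nabla\Psi(x)|+|\nabla^2\Psi(x)|\lesssim|x|^{-d-a}\qquad(|x|\ge r_0).
\]
\As{P2} One of the following holds.

\noindent\emph{Smooth case.} $\Psi$ is smooth on $\R^d$ and superstable. That is, for some $c_1,c_2>0$ and all finite configurations,
\begin{equation}\label{ss}
\sum_{1\le i<j\le n}\Psi(y_i-y_j)\ge c_1\sum_QN_Q^2-c_2n .
\end{equation}
\emph{Steep case.} There is $s>0$ with $s(s-d)>2d$ such that, for $0<|x|\le r_0$,
\[
-\nabla\Psi(x)=f(|x|)x,\qquad c\le|x|^{s+2}f(|x|)\le C,\qquad|\nabla^2\Psi(x)|\lesssim|x|^{-s-2}.
\]

In the steep case $s>d$, and
\begin{gather}
\beta\Psi(x)\ge c|x|^{-s}1_{\{|x|\le r_0\}}-C\jp x^{-d-a},\label{low}\\
\sum_{y_i,y_j\in Q,\ 0<r_{ij}\le r_0}r_{ij}^{-s}\ge cN_Q^{1+s/d}-C.\label{pack}
\end{gather}
For \eqref{pack}, cut $Q$ into at most $N_Q/2$ cubes of diameter $O(N_Q^{-1/d})$; at least half of the points share their cube with another point. It follows that \eqref{ss} holds in the steep case too.

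By a Gibbs measure we mean a tempered grand canonical Gibbs measure for $\beta\Psi$, at any activity. Ruelle's bound $\exp\sum_Q(-\gamma N_Q^2+\delta N_Q)$ on the local densities gives the first lemma.

\begin{lemma}[{\cite[Section 5]{Ru}}]\label{l:Ru}
For a Gibbs measure $\mu$ there are $c,C$ such that $E^\mu\exp(c\sum_{Q\in\mathcal Q}N_Q^2)\le e^{C\#\mathcal Q}$ for every finite family $\mathcal Q$ of cubes.
\end{lemma}

\begin{lemma}[{\cite{O}; \cite[Lemmas 9.1, 9.2, 10.2 and Section 13.2]{OT}}]\label{l:weak}
Let $d\ge2$ and let $\mu$ be a Gibbs measure. Then \eqref{isde} has a weak solution such that $\XX$ satisfies \As{SIN} and is stationary and reversible with law $\mu$. Here $\X_0$ is any fixed measurable labeling of $\XX_0$.
\end{lemma}
We call this the \emph{equilibrium solution}. It is constructed from Dirichlet forms, independently of the tail theorems.

Finally, suppose that $\#\{i:|x_i|\le R\}\le R^{d+1}$ for large $R$. The H\"older norm of Brownian motion has a Gaussian tail. Hence almost surely, for all large $R$,
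\begin{equation}\label{BM}
|B^i_t-B^i_u|\le\ell\,|t-u|^{1/4}\qquad(|x_i|\le R,\ \ t,u\le T).
\end{equation}

\section{The main theorems: Theorems \ref{t:1}--\ref{t:4}.}\label{s:3}
\subsection{ISDE and sub-ballistic solutions.}
We consider a general force $F$; in \eqref{isde}, $F=-\frac\beta2\nabla\Psi$.

\smallskip\noindent\As{F} For some $\sigma\ge0$ and $a\in(0,1]$, put $\omega(x)=|x|^{-\sigma}$ for $|x|\le1$ and $\omega(x)=|x|^{-d-a}$ for $|x|>1$. The map $F$ is $C^1$ off the origin, and on all of $\R^d$ if $\sigma=0$. Moreover $|\nabla F|\lesssim\omega$, and $|F(x)|\lesssim|x|^{-d-a}$ for $|x|\ge1$.

\smallskip
Under \As{P1}--\As{P2} this holds with $\sigma=0$ in the smooth case and $\sigma=s+2$ in the steep case. Put $b_i(\mathbf y)=\sum_{j\ne i}F(y_i-y_j)$.

\begin{definition}[solution]
Let $\x=(x_i)$ be a sequence of points and $\B$ a sequence of continuous paths starting at $0$. A \emph{solution with data} $(\x,\B)$ on $[0,T]$ is a sequence $\Y$ of continuous paths such that, for each $i$, the series $b_i(\Y_t)$ converges absolutely for a.e.\ $t$, its sum is integrable in $t$, and
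\[
Y^i_t=x_i+B^i_t+\int_0^tb_i(\Y_u)\,du\qquad(t\le T).
\]
\end{definition}

\begin{definition}[sub-ballistic]\label{d:SB}
$\Y$ is \emph{sub-ballistic} on $[0,T]$ if there are $\theta<1$ and $\ep>0$ with the following property. For all large $R$, $[0,T]$ can be cut into at most $R^\theta$ intervals, on each of which every $Y^i$ with $|x_i|\le R$ oscillates by at most $R^{-\ep}$.
\end{definition}

\subsection{Main theorem I: a criterion without reference measure.}
Put $K_{z,L}(\mathbf y)=\max_{i:\,|y_i-z|\le L}\sum_{j\ne i}\omega(y_i-y_j)$, with $\max\emptyset=0$. The next two conditions concern one random solution $\X$ with data $(\x,\B)$, where $\x=\X_0$.

\smallskip\noindent\As{LOG} For each $T$ there is $m\ge1$ such that almost surely, for all large $R$, all $|x_i|\le R$ and all $t,u\le T$,
\[
|X^i_t-X^i_u|\le\ell^m|t-u|^{1/4},\qquad\sum_{j\ne i}\omega(X^i_t-X^j_t)\le\ell^m.
\]
\As{EXP} For all $T,q,M>0$ there are events $\Omega_R$, which almost surely occur for all large $R$, such that for large $R$ and every step function $\gamma:[0,T]\to S_R$,
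\[
E\Big[\exp\Big(q\int_0^TK_{\gamma(t),\ell^M}(\X_t)\,dt\Big);\,\Omega_R\Big]\le R.
\]

\begin{theorem}\label{t:1}
Assume \As{F}, \As{LOG} and \As{EXP}. For each $T$ the following hold.

\noindent(1) Almost surely, $\X$ is the only sub-ballistic solution on $[0,T]$ with data $(\X_0,\B)$.

\noindent(2) There is a Borel map $\Theta_T$ such that $\X|_{[0,T]}=\Theta_T(\X_0,\B|_{[0,T]})$ a.s. Thus $\X$ is a strong solution.

\noindent(3) On any probability space, let $\Y$ be a.s.\ a sub-ballistic solution whose data $(\Y_0,\B')$ have a law absolutely continuous with respect to that of $(\X_0,\B)$. Then $\Y|_{[0,T]}=\Theta_T(\Y_0,\B'|_{[0,T]})$ a.s.
\end{theorem}
In particular, pathwise uniqueness and uniqueness in law hold in the sub-ballistic class. The competing solution need not satisfy \As{LOG} or \As{EXP}.

\subsection{Main theorem II: Gibbsian initial data.}
\begin{theorem}\label{t:2}
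Let $d\ge2$ and $\beta>0$, assume \As{P1}--\As{P2}, and let $\mu$ be any Gibbs measure.

\noindent(1) For $\mu$-a.e.\ configuration, any labeling $\x$ of it, and almost every Brownian path $\B$, the ISDE \eqref{isde} has exactly one sub-ballistic solution with data $(\x,\B)$ on each $[0,T]$. This solution is strong. Started from $\mu$, it is the equilibrium solution.

\noindent(2) Consider a weak solution whose unlabeled law at time $t\ge0$ is $f_t\,d\mu$, where $\int_0^T\|f_t\|_{L^p(\mu)}dt<\infty$ for some $p>1$. It coincides on $[0,T]$ with the solution in (1).

\noindent(3) For every tail event $\mathsf A$ and every $t$, the solution in (1) started from $\mu$ satisfies $1_{\mathsf A}(\XX_t)=1_{\mathsf A}(\XX_0)$ a.s.
\end{theorem}
Remark 12.1 of \cite{OT} leaves open whether the Dirichlet form diffusion of a measure with non-trivial tail preserves the tail, and whether other solutions may change it. For these potentials, (1) and (3) show that it does preserve the tail, and that there is no other sub-ballistic solution.

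\subsection{Main theorem III: explicit initial data.}
\begin{theorem}\label{t:3}
Let $1\le d\le4$ and $\beta>0$, and assume \As{P1} and the smooth case of \As{P2}. Let $\x$ be any sequence such that
\begin{equation}\label{init}
\sum_{Q\cap S(z,\rho)\ne\emptyset}N_Q^2\lesssim\rho^d+\log(2+|z|)\qquad(z\in\R^d,\ \rho\ge1).
\end{equation}
Then for almost every $\B$ the ISDE \eqref{isde} has exactly one sub-ballistic solution with data $(\x,\B)$ on each $[0,T]$, and this solution is strong.
\end{theorem}

\subsection{The role of the growth condition.}
\begin{theorem}\label{t:4}
There are a gradient ISDE in $\R^2$ with unit diffusion matrix, given by a free potential $\Phi(x)$ and a pair potential $\Psi(x,y)$ of finite range in the first coordinate, and a random point field $\mu$ satisfying \As{TT}, with the following properties.

\noindent(1) There are two different strong solutions with the same initial configuration, of law $\mu$, and the same Brownian motion. One of them is stationary and reversible. Both satisfy \As{AC}, \As{IFC}, \As{SIN} and \As{NBJ}.

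\noindent(2) There is a weak solution which satisfies these four conditions and is not strong.
\end{theorem}
The example concerns the general theorem of \cite{OT}. It does not show that uniqueness fails in the particular models to which that theorem has been applied.

The next lemma shows that sublinear growth of the drift is enough for a solution to be sub-ballistic.

\begin{lemma}\label{l:SG}
Let $\Y$ be a solution whose data satisfy \eqref{BM}. Suppose that for some $\theta\in(0,1)$ the function $g(t)=\sup_i|b_i(\Y_t)|(1+|Y^i_t|)^{-\theta}$ is integrable on $[0,T]$. Then $\Y$ is sub-ballistic.
\end{lemma}
\begin{proof}
Let $|x_i|\le R$. Gronwall's lemma gives $\sup_{t\le T}|Y^i_t|\lesssim R$. Therefore
\begin{equation}\label{mod}
|Y^i_t-Y^i_u|\le\ell|t-u|^{1/4}+CR^\theta\int_u^tg .
\end{equation}
Take $\theta'\in(\theta,1)$ and cut $[0,T]$ into $\lfloor R^{\theta'}\rfloor$ intervals on which $1+g$ has equal integrals.
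\end{proof}

\begin{remark}\label{r:open}
The statement one would most like is uniqueness with no growth condition, for all potentials of Ruelle's class and for logarithmic and Coulomb potentials. We fall short of it in three ways.

(1) We do not cover logarithmic or Coulomb potentials, in particular the Ginibre model.

(2) For Riesz potentials we miss the range $d<s\le\frac12(d+\sqrt{d^2+8d})$. The only integer in it is $d+1$, when $d\ge2$.

(3) We do not know whether solutions that are not sub-ballistic exist under \As{P1}--\As{P2}, even subject to the four conditions of \cite{OT}. By \eqref{drift} below, \As{AC} makes $g(t)$ finite for a.e.\ $t$. What it does not give is integrability in $t$.
\end{remark}

\section{Solutions and moving fronts: Proof of Theorem \ref{t:1}.}\label{s:4}
Fix $T$ and take $m$ from \As{LOG}. All estimates in this section are for large $R$. Put $X^{ij}=X^i-X^j$. The second bound in \As{LOG}, at $t=0$, gives
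\begin{equation}\label{count}
\#\{j:|x_j-y|\le1\}\lesssim(\log(R+|y|))^m\qquad(y\in\R^d).
\end{equation}
If $\sigma>0$, the same bound gives $|X^{ij}_t|\ge\ell^{-m/\sigma}$ for $|x_i|\le R$. So, whether or not $\sigma>0$, there is $c_0$ depending only on $F$ such that, for every fixed $\ep>0$,
\begin{equation}\label{lip}
|F(X^{ij}_t+h)-F(X^{ij}_t)|\le c_0\,\omega(X^{ij}_t)|h|\qquad(|x_i|\le R,\ |h|\le6R^{-\ep}).
\end{equation}

\subsection{A random walk.}
Put $M=4(m+1)/a$ and $L=\ell^M$. Let $\gamma$ be the rate-one random walk on $L\Z^d$ whose jump law $\pi(z)$ is proportional to $\jp{z/L}^{-d-a}$. It is independent of $\X$, and its law from $z$ is denoted by $\mathbf P_z$. Put $V_z(t)=K_{z,3\sqrt dL}(\X_t)$ for $z\in S_R$, and $V_z=0$ otherwise. Define
\[
Z_R=\max_{z\in L\Z^d\cap S_R}\mathbf E_z\exp\Big(4c_0\int_0^TV_{\gamma(r)}(T-r)\,dr\Big).
\]
\begin{lemma}\label{l:Z}
Almost surely $Z_R=R^{o(1)}$. Moreover, for $t\le T$ and $z\in L\Z^d\cap S_R$,
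\begin{equation}\label{Zt}
\mathbf E_z\exp\Big(4c_0\int_0^tV_{\gamma(r)}(t-r)\,dr\Big)\le e^TZ_R.
\end{equation}
\end{lemma}
\begin{proof}
Let $q\ge1$. Apply Jensen's inequality under $\mathbf P_z$, and then \As{EXP}, with parameters $4c_0q$ and $M+1$, to each path of the walk. This gives $E[Z_R^q;\Omega_R]\lesssim R^{d+1}$. By the Borel--Cantelli lemma $Z_R\le R^{(d+3)/q}$ for large $R$, and $q$ is arbitrary. For \eqref{Zt}, keep in the definition of $Z_R$ only the walks that do not jump before time $T-t$, and use $V\ge0$.
\end{proof}

\subsection{The front.}
Fix a realization for which \As{LOG} and Lemma \ref{l:Z} hold. Let $\Y$ be any sub-ballistic solution with the same data, and put $\delta_i=Y^i-X^i$. We may assume that $\theta\ge1/2$ and $\ep\le\min\{1/9,a(1-\theta)/10\}$. Put
\[
\eta=R^{-\ep},\qquad\la=R^{(1-\theta)/2}.
\]
Refine the partition in Definition \ref{d:SB} to mesh $R^{-1/2}$. We obtain times $0=t_0<\dots<t_n=T$, with $n\lesssim R^\theta$, such that every $\delta_i$ with $|x_i|\le R$ oscillates by at most $2\eta$ on each $[t_k,t_{k+1}]$. Put
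\[
R_k=R/2-k\la,\qquad I_k=\{i:|x_i|\le R_k\}.
\]
Since $n\la=o(R)$, we have $R_n\ge R/4$.

\begin{proposition}\label{p:front}
For large $R$ and all $k\le n$, we have $|\delta_i(t)|\le\eta$ for $i\in I_k$ and $t\le t_k$.
\end{proposition}
\begin{proof}
The case $k=0$ is trivial. Assume the claim for $0,\dots,k$, and let $t\le t_{k+1}$. Then $|\delta_j(t)|\le3\eta$ for $j\in I_k$.

\emph{Particles behind the front.} Let $j\notin I_k$ with $|x_j|\le R$. Let $h$ be the largest index with $j\in I_h$, or $h=0$ if there is none. Then $|\delta_j|\le\eta$ up to time $t_h$, and $k+1-h\le2+(|x_j|-R_k)/\la$. Hence
\[
|\delta_j(t)|\le1+(|x_j|-R_k)/\la .
\]
If $|x_j|>R$, then Definition \ref{d:SB} and \As{LOG}, applied at radius $\lceil|x_j|\rceil$, give $|Y^j_t-x_j|+|X^j_t-x_j|\lesssim|x_j|^\theta$.

Now let $|x_i|\le R_k-\la/2$ and $j\notin I_k$. Then $|x_i-x_j|\ge\la/2+|x_j|-R_k$. By the preceding bounds, both $|X^{ij}_t|$ and $|Y^i_t-Y^j_t|$ are at least $|x_i-x_j|/2$. By \As{F} and \eqref{count}, all such $j$ together contribute $O(\ell^m\la^{-a})$ to either drift. With \eqref{lip} we obtain, for a.e.\ $t$,
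\begin{equation}\label{dd}
|\delta_i'|\le c_0\sum_{j\in I_k\setminus\{i\}}\omega(X^{ij}_t)(|\delta_i|+|\delta_j|)+\la^{-a/2}.
\end{equation}

\emph{Coarse graining.} For $z\in L\Z^d$ put
\[
w_z(x)=\big(1-|x-z|_\infty/2L\big)_+,\qquad u_z(t)=\max_{i\in I_k}w_z(x_i)|\delta_i(t)|\le1 .
\]
Let $z(j)$ be a point of $L\Z^d$ nearest to $x_j$. Then $|\delta_j|\le2u_{z(j)}$ for $j\in I_k$. Let $D=L\Z^d\cap S(0,R_k-2\la/3)$. If $z\in D$ and $w_z(x_i)>0$, then \eqref{dd} applies to $i$. We claim that in this case
\begin{equation}\label{ker}
2c_0\sum_{j\in I_k\setminus\{i\}:\,z(j)=z'}\omega(X^{ij}_t)\,|w_z(x_i)-w_z(x_j)|\le\pi(z'-z)\qquad(z'\in L\Z^d).
\end{equation}
The particles of $I_k$ move by $O(\ell^m)=o(\sqrt L)$ in $\X$. So if $|z'-z|_\infty\ge6L$, then by \eqref{count} the left side is $O(\ell^mL^{-a}\jp{(z'-z)/L}^{-d-a})$. For the remaining $z'$ we have $\pi(z'-z)\ge c$. There the terms with $|x_i-x_j|\le\sqrt L$ sum to $O(\ell^mL^{-1/2})$ by \As{LOG}, and the others sum to $O(\ell^mL^{-a/2})$ by \eqref{count}. Since $\ell^mL^{-a/2}\to0$, \eqref{ker} follows.

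Take a maximizing $i$ in the definition of $u_z$. Multiply \eqref{dd} by $w_z(x_i)$, and use
\[
w_z(x_i)|\delta_j|\le u_z+2|w_z(x_i)-w_z(x_j)|\,u_{z(j)}.
\]
For $z\in D$ and a.e.\ $t$ this gives
\[
u_z'\le\sum_{z'}\pi(z'-z)(u_{z'}-u_z)+(1+2c_0V_z)u_z+\la^{-a/2},\qquad u_z(0)=0.
\]

\emph{Conclusion.} Let $\tau$ be the exit time of the walk from $D$. The Feynman--Kac formula, the Schwarz inequality and \eqref{Zt} give, for $z\in D$,
\begin{align*}
u_z(t)&\le\mathbf E_z\Big[e^{T+2c_0\int_0^tV_{\gamma(r)}(t-r)dr}\big(T\la^{-a/2}+1_{\{\tau\le t\}}\big)\Big]\\
&\lesssim Z_R^{1/2}\big(\la^{-a/2}+\mathbf P_z(\tau\le T)^{1/2}\big).
\end{align*}
Let $i\in I_{k+1}$ and $z=z(i)$. To leave $D$ the walk must travel at least $\la/4$. Its jumps, divided by $L$, have a finite moment of order $a/2$, and $r\mapsto r^{a/2}$ is subadditive. Hence $\mathbf P_z(\tau\le T)\lesssim(L/\la)^{a/2}$. Therefore
\[
|\delta_i(t)|\le2u_z(t)\le R^{-a(1-\theta)/8+o(1)}\le\eta .
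\]
None of the constants depends on $k$, so the induction is complete.
\end{proof}

\noindent\emph{Proof of Theorem \ref{t:1}.}
By \As{LOG}, $\X$ is sub-ballistic. Proposition \ref{p:front} gives $\sup_{t\le T}|\delta_i(t)|\le R^{-\ep}$ for $|x_i|\le R/4$. Letting $R\to\infty$ proves (1), with a null set that does not depend on $\Y$.

For (2) we argue as Yamada and Watanabe \cite{YW}. Take two copies of $\X|_{[0,T]}$ that are conditionally independent given $(\X_0,\B|_{[0,T]})$. Both are sub-ballistic solutions, so they coincide by (1). Thus the conditional law is a point mass.

We deduced (1) from a Borel property of $(\X,\B)|_{[0,T]}$. Hence, for almost all data, the value of $\Theta_T$ is the only sub-ballistic solution. This gives (3).\qed

\section{Close encounters in equilibrium: Proof of Theorem \ref{t:2}.}\label{s:5}
We verify \As{LOG} and \As{EXP} for the equilibrium solution $\X$.

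\subsection{Local energies.}
Put
\[
h_Q=N_Q^2+\sum_{y_i\in Q}\ \sum_{j\ne i:\,r_{ij}\le r_0}r_{ij}^{-s},\qquad\cH(z,\rho)=\sum_{Q\cap S(z,\rho)\ne\emptyset}h_Q .
\]
In the smooth case the double sum is omitted.

\begin{lemma}\label{l:static}
There are $c,C$ such that $E^\mu e^{c\cH(z,\rho)}\le e^{C\rho^d}$ for all $z$ and all $\rho\ge1$.
\end{lemma}
\begin{proof}
In the smooth case this is Lemma \ref{l:Ru}. In the steep case, let $\Lambda$ be a union of $O(\rho^d)$ cubes that contains all the points involved. Let $\mathcal E$ be the sum of $r_{ij}^{-s}$ over the pairs in $\Lambda$ with $r_{ij}\le r_0$. Put $k_{Q'}=\sum_{Q\subset\Lambda}\jp{Q-Q'}^{-d-a}$, so that $k_{Q'}\le C$ and $\sum_{Q'}k_{Q'}\lesssim\rho^d$.

Given the configuration outside $\Lambda$, the partition function is at least $1$. By \eqref{low}, for any $\ep>0$ the Boltzmann factor is at most
\[
\exp\Big(-c\mathcal E+C_\ep\sum_{Q\subset\Lambda}N_Q^2+\ep\sum_{Q'\not\subset\Lambda}k_{Q'}N_{Q'}^2\Big).
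\]
By \eqref{pack} and $s>d$, the second term is at most $c\mathcal E/2+C'_\ep\rho^d$. Hence
\[
E^\mu e^{c\mathcal E/2}\le e^{C\rho^d}E^\mu\exp\Big(\ep\sum_{Q'}k_{Q'}N_{Q'}^2\Big).
\]
Write $k=\int_0^C1_{\{k>t\}}dt$ and use H\"older's inequality and Lemma \ref{l:Ru}. For small $\ep$ the last expectation is at most $\exp(C\sum k_{Q'})$. Finally $\cH(z,\rho)\lesssim\mathcal E+\rho^d$ by \eqref{pack}.
\end{proof}

Consequently $G=1+\sup_Qh_Q/\log(2+|Q|)$ has moments of all orders under $\mu$. By \As{P1}--\As{P2},
\begin{equation}\label{drift}
|b_i(\mathbf y)|\lesssim G^2\log^2(2+|y_i|).
\end{equation}
For a constant $C_0$, let $\cG_R$ be the set of configurations such that
\[
\cH(z,\rho)\le C_0(\rho^d+\ell)\qquad(|z|\le2R,\ \rho\ge1).
\]
On $\cG_R$, for $|y_i|\le2R$, the Schwarz inequality and summation over dyadic shells give
\begin{equation}\label{far}
\sum_j\jp{y_i-y_j}^{-d-a}\lesssim\ell^{1/2}.
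\end{equation}
In the steep case we also have $\sum_{j\ne i:\,r_{ij}\le r_0}r_{ij}^{-s-2}\lesssim\ell^{(s+2)/s}\le\ell^2$.

\begin{lemma}\label{l:unif}
There is $C_0$ such that the events $\Omega_R=\{\XX_t\in\cG_R\text{ for all }t\le T\}$ almost surely occur for all large $R$. Moreover \As{LOG} holds.
\end{lemma}
\begin{proof}
By stationarity $\int_0^TG(\XX_t)^4dt<\infty$ a.s. As in Lemma \ref{l:SG}, $\sup_t|X^i_t|\lesssim R$ for $|x_i|\le R$. Then \eqref{BM}, \eqref{drift} and the Schwarz inequality give the first bound of \As{LOG} with $m=3$.

By Lemma \ref{l:static} and the Borel--Cantelli lemma, there is a deterministic $C$ with the following property. For large $R$, $\cH(z,\rho)\le C(\rho^d+\ell)$ at all times in $R^{-1}\Z\cap[0,T]$, for all $z\in\Z^d\cap S_{6R}$ and all integers $1\le\rho\le6R$.

A particle that visits $S_{4R}$ starts in $S_{5R}$, and moves by at most $R^{-1/5}$ between two consecutive such times. In the steep case, its distance from the other particles at those times is at least $c\ell^{-1/s}$. Hence, for the cubes meeting $S_{3R}$, $h_Q$ at any time is at most a constant times the sum of $h_{Q'}$ over nearby cubes at the preceding grid time. This proves the bound defining $\cG_R$ for $\rho\le R$. For $\rho>R$, use it with $\lceil\rho\rceil$ in place of $R$. The second bound of \As{LOG} now follows from \eqref{far} and the line after it.
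\end{proof}

In the smooth case \eqref{far} also gives \As{EXP}. For the next two subsections we assume the steep case.

\subsection{Time reversal.}
We consider vector fields $v=(v_k)$, which assign a vector to each particle of a configuration in a way that does not depend on the labels. We require $v$ to be smooth on $n$-particle configurations without collisions, for every $n$. We also require that almost surely only finitely many particles are involved in $v(\XX_t)$ for $t\le T$. Put
\[
\Gamma[v]=\sum_k\Big(v_k\cdot b_k+\tfrac12\nabla_k\cdot v_k-\tfrac12|v_k|^2\Big).
\]
\begin{lemma}\label{l:LZ}
If $t\mapsto v^t$ is a deterministic step function with values in such fields, then $E\exp\int_0^T\Gamma[v^t](\XX_t)\,dt\le1$.
\end{lemma}
\begin{proof}
Let $J=\sum_k\int_0^Tv_k\cdot dX^k$ and $\mathcal M=J-\int_0^Tv\cdot b\,dt=\sum_k\int_0^Tv_k\cdot dB^k$. Then
\begin{equation}\label{sm}
E\exp\Big(-\mathcal M-\frac12\int_0^T|v|^2dt\Big)\le1 .
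\end{equation}
The integral $J$ is the limit in probability of Riemann sums, and these are functionals of the unlabeled path. Define $\hat J$ and $\hat{\mathcal M}$ in the same way from $\XX_{T-t}$ and $v^{T-t}$. By reversibility \eqref{sm} holds for $\hat{\mathcal M}$ as well.

Take a partition that contains the jump times of $v^t$. The two Riemann sums add up to $-\sum\Delta v\cdot\Delta X$. On the event that only the first $n$ particles are involved, It\^o's formula shows that this converges to $-\int_0^T\dv v\,dt$. These events exhaust the probability space. Hence
\[
\mathcal M+\hat{\mathcal M}=-\int_0^T(2v\cdot b+\dv v)\,dt .
\]
The lemma follows from the two versions of \eqref{sm} and the Schwarz inequality.
\end{proof}

\subsection{An expanding vector field.}
Let $\ep\in(0,1/5]$ be small, depending only on $s$ and $d$. Let $\chi$ be smooth with $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
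\[
g_\la(x)=\chi(|x|/\la)\,|x|^{\ep-1}x,\qquad g_\la(0)=0.
\]
\begin{lemma}\label{l:vir}
On $\cG_R$, for $|y_i|\le2R$ and large $\la$,
\[
\sum_kg_\la(y_k-y_i)\cdot b_k\ge c\sum_{j\ne i:\,r_{ij}\le r_0}r_{ij}^{-s-1+\ep}-C\la^{\ep-1}(\la^d+\ell).
\]
\end{lemma}
\begin{proof}
Put $g_k=g_\la(y_k-y_i)$ and $w_Q=\jp{\operatorname{dist}(y_i,Q)}^{\ep-1}$. Since $F$ is odd, the left side equals $\sum_{k<l}(g_k-g_l)\cdot F(y_k-y_l)$. We divide the pairs into three groups.

First take the pairs with $r_{kl}\le r_0$ and both points in $S(y_i,\la)$. For $|x|\le\la$ the matrix $\nabla g_\la(x)$ is symmetric and at least $\ep|x|^{\ep-1}$. Also $F(y_k-y_l)$ is a positive multiple of $y_k-y_l$. So each such pair contributes at least $c\,r_{kl}^{-s}\max(r_{ik},r_{il})^{\ep-1}$. Keep the pairs that contain $i$ and the pairs that lie in a common cube. By \eqref{pack} this group contributes at least
\begin{equation}\label{gain}
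c\sum_{j\ne i:\,r_{ij}\le r_0}r_{ij}^{-s-1+\ep}+\sum_{Q\subset S(y_i,\la)}w_Q\big(cN_Q^{1+s/d}-C\big).
\end{equation}

For the other pairs with $r_{kl}\le r_0$ we have $|g_k-g_l|\lesssim\la^{\ep-1}r_{kl}$. They contribute at least $-C\la^{\ep-1}\cH(y_i,3\la)$.

For the pairs with $r_{kl}>r_0$ we use $|F(x)|\lesssim\jp x^{-d-1-a}$ and
\[
|g_\la(x)-g_\la(x')|\lesssim\jp{x-x'}\min\big(\jp x^{\ep-1},\jp{x'}^{\ep-1}\big).
\]
Their contribution is bounded in absolute value by a constant times
\begin{multline*}
\sum_{Q\cap S(y_i,2\la)\ne\emptyset}\ \sum_{Q'}\jp{Q-Q'}^{-d-a}\big(w_QN_Q^2+w_{Q'}N_{Q'}^2\big)\\
\lesssim\sum_{Q\subset S(y_i,\la)}w_QN_Q^2+\la^{\ep-1}\sum_{n\ge0}2^{-n(d+a)}\cH(y_i,2^{n+2}\la).
\end{multline*}
The last term is $O(\la^{\ep-1}(\la^d+\ell))$. Since $s>d$, the first term is absorbed by \eqref{gain} at a cost of $C\sum_{Q\subset S(y_i,\la)}w_Q\lesssim\la^{d-1+\ep}$.
\end{proof}

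\begin{proposition}\label{p:exp}
Let $q>0$, $M\ge2$ and $L=\ell^M$. For large $R$ and each $z\in S_R$ there is a vector field $v$ as above such that $\Gamma[v]\ge qK_{z,L}-o(\ell)$ on $\cG_R$, uniformly in $z$.
\end{proposition}
\begin{proof}
Put $\Lambda=\ell^{1-\ep}$ and
\[
\kappa_i=\Lambda+\sum_{j\ne i}\chi(2r_{ij}/r_0)\,r_{ij}^{-s-2},\qquad u_i=\kappa_i^{1/(s+2)},\qquad\la_i=u_i^{1+5\ep}.
\]
Let $v^i_k=u_i^{1+2\ep}g_{\la_i}(y_k-y_i)$. From now on we work on $\cG_R$, with $|y_i|\le2R$. The definitions and \eqref{far} give
\begin{equation}\label{kap}
r_{ij}^{-1}\lesssim u_i\lesssim\ell^{1/s},\qquad\sum_k|\nabla_k\kappa_i|\lesssim u_i\kappa_i,\qquad\ell\le u_i^{s+2+O(\ep)},
\end{equation}
and $\sum_{j\ne i}\omega(y_i-y_j)\le\kappa_i+C\ell^{1/2}$.

\emph{One center.} We drop the index $i$ from $u,\kappa,\la$. We have $u^{1+2\ep}\la^{\ep-1}\le u^{-\ep}$, $\la^d\le\kappa$ and $u^{-\ep}\ell=o(\ell)$. By Lemma \ref{l:vir} and $r_{ij}^{-1}\lesssim u$,
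\[
v^i\cdot b\ge cu^\ep(\kappa-\Lambda)-C\kappa-o(\ell).
\]
Let $n$ be the number of points in $S(y_i,2\la)$. By \eqref{pack}, $N_Q^{1+s/d}\lesssim h_Q$. So H\"older's inequality gives
\[
n\lesssim(\la^d+\ell)^{d/(d+s)}\la^{ds/(d+s)}\lesssim u^{d(2s+2)/(d+s)+O(\ep)}.
\]
The hypothesis $s(s-d)>2d$ says exactly that $d(2s+2)/(d+s)<s$. Hence, for small $\ep$,
\[
|v^i|^2\lesssim u^{2+O(\ep)}n\lesssim\kappa .
\]
Next, $\dv g_\la\ge-C\la^{\ep-1}$ and $v^i_i=0$. Moreover $\nabla_k\kappa$ vanishes unless $r_{ik}\le r_0$, and there $|g_\la|\le1$ and $\partial_\la g_\la=0$. Since $s>2$, \eqref{kap} gives
\[
\dv v^i\ge-Cu^{-\ep}n-Cu^{2+2\ep}\ge-C\kappa-o(\ell).
\]
Finally $u^\ep\ge\Lambda^{\ep/(s+2)}\to\infty$ and $\Lambda=o(\ell)$. So for large $R$,
\begin{equation}\label{one}
\Gamma[v^i]\ge(cu^\ep-C)(\kappa-\Lambda)-o(\ell)\ge4q\kappa_i-o(\ell).
\end{equation}

\emph{Choice of the center.} Put $a_i=\chi(|y_i-z|/L)\kappa_i$. Fewer than $L^{d+1}$ of these numbers are nonzero. Let $\nu$ be the least integer with $2^\nu\ge4L^{d+1}$, so that $\nu\lesssim\log\ell$. Define
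\[
p_i=a_i^\nu\Big/\Big(1+\sum_ja_j^\nu\Big),\qquad v=\sum_ip_iv^i .
\]
These formulas define $v$ on all configurations without collisions. By \As{SIN} it meets the requirements of Lemma \ref{l:LZ}.

On $\cG_R$, H\"older's inequality gives $\sum_ja_j^{\nu-1}\le2(1+\sum_ja_j^\nu)$. Also $\kappa_j\lesssim L$. By \eqref{kap},
\[
\sum_{i,k}|\nabla_kp_i|\lesssim\nu\,\ell^{1/s},\qquad|v^i_k|\lesssim\ell^{(1+O(\ep))/s}.
\]
Thus the derivatives of the $p_i$ contribute $o(\ell)$ to $\dv v$, again because $s>2$. By convexity $|v|^2\le\sum_ip_i|v^i|^2$. So \eqref{one} gives
\[
\Gamma[v]\ge4q\sum_ip_ia_i-o(\ell).
\]
If $S(z,L)$ contains no point, then $K_{z,L}=0$ and we are done. Otherwise $a^*=\max_ia_i\ge\Lambda\ge2$. By the choice of $\nu$, the indices with $a_i>a^*/2$ carry total weight at least $1/2$. Hence $\sum_ip_ia_i\ge a^*/4$. Since $K_{z,L}\le a^*+C\ell^{1/2}$, the proof is complete.
\end{proof}

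\subsection{Completion of the proof.}
\noindent\emph{Proof of Theorem \ref{t:2}.}
In the steep case, apply Lemma \ref{l:LZ} to the fields of Proposition \ref{p:exp} with $z=\gamma(t)$. The expectation in \As{EXP} is then at most $e^{o(\ell)}\le R$. The restriction $M\ge2$ is harmless, because $K_{z,L}$ increases with $L$. So \As{LOG} and \As{EXP} hold in both cases. Theorem \ref{t:1} and Fubini's theorem give (1); a change of labels only permutes the Brownian motions.

For a solution $\Y$ as in (2), H\"older's inequality gives $E\int_0^TG(\mathsf Y_t)^2dt<\infty$. By \eqref{drift} and Lemma \ref{l:SG}, $\Y$ is sub-ballistic, and (1) applies.

For (3), let $\mathsf A$ be a tail event with $\mu(\mathsf A)>0$. Then $\mu(\cdot\,|\,\mathsf A)$ is again a Gibbs measure, and its equilibrium solution is sub-ballistic. By Theorem \ref{t:1} (3) it is given by the same maps $\Theta_T$. Therefore $\XX_t\in\mathsf A$ a.s.\ on $\{\XX_0\in\mathsf A\}$. The same holds for the complement of $\mathsf A$.\qed

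\section{Non-equilibrium solutions: Proof of Theorem \ref{t:3}.}\label{s:6}
Let $\X^n$ solve \eqref{isde} for the first $n$ particles only, starting from $x_1,\dots,x_n$.

\begin{proposition}\label{p:apriori}
For each $T$ there is $C$ such that, for all large $J$ and all $n$, with probability at least $1-Ce^{-J}$,
\[
N_Q(\X^n_t)\le C\big(J+\log(2+|Q|)\big)^{1/2}\qquad\text{for all $Q$ and all }t\le T.
\]
\end{proposition}
\begin{proof}
\emph{A local energy.} Let $\alpha=d+a/2$ and $w(x)=\jp{(x-z)/\rho}^{-\alpha}$, where $z\in\Z^d$ and $\rho\ge1$. Write $w_i=w(y_i)$ and $k(x)=\jp x^{-d-a}$. Uniformly in $z$ and $\rho$ we have $|\nabla w|\lesssim w/\rho$, $|\nabla^2w|\lesssim w$, and
\begin{equation}\label{w}
|w_i-w_j|\lesssim(w_i+w_j)\min(1,r_{ij}/\rho),\qquad\sum_{Q'}\jp{Q-Q'}^{-\alpha}w(Q')\lesssim w(Q).
\end{equation}
Put
\[
W=\sum_Qw(Q)N_Q^2,\qquad H=\sum_{i<j}\frac{w_i+w_j}2\,\Psi(y_i-y_j)+c_2\sum_iw_i .
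\]
Then $H\lesssim W$ by \eqref{w}. Apply \eqref{ss} to the points with $w_i>t$ and integrate over $t$. This shows that $H\ge cW$ if $(w_i+w_j)/2$ is replaced by $\min(w_i,w_j)$. By \eqref{w} the replacement costs $O(\rho^{-a/2}W)$. So $cW\le H\le CW$ for large $\rho$.

Differentiating, we find $\sum_i|\Delta_iH|\lesssim W$ and
\[
\nabla_iH=-\frac2\beta w_ib_i+e_i,\qquad|e_i|\lesssim\rho^{-1}\sum_j(w_i+w_j)k(y_i-y_j),
\]
where the sum includes $j=i$. Put $m_Q=\sum_{Q'}(w(Q)+w(Q'))k(Q-Q')N_{Q'}^3$. H\"older's inequality and \eqref{w} give $|e_i|\lesssim\rho^{-1}w(Q)^{2/3}m_Q^{1/3}$ for $y_i\in Q$. They also give $\sum_Qm_Q\lesssim\sum_Qw(Q)N_Q^3$. Therefore
\[
\sum_i|e_i|^2/w_i\lesssim\rho^{-2}\sum_Qw(Q)N_Q^3 .
\]
Let $\mathcal M$ be the martingale part of $H(\X^n_t)$. Its quadratic variation $[\mathcal M]$ grows at a rate $\lesssim\sum_i(w_i|b_i|^2+|e_i|^2/w_i)$. The drift of $H$ contains the term $-\frac2\beta\sum_iw_i|b_i|^2$. So for a small constant $\ep>0$, It\^o's formula gives
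\begin{equation}\label{ito}
W_t\lesssim W_0+\sup_u\big(\mathcal M_u-\ep[\mathcal M]_u\big)+\int_0^t\Big(W_u+\rho^{-2}\sum_Qw(Q)N_Q(u)^3\Big)du .
\end{equation}

\emph{A bootstrap.} Put $\rho_z=(J+\log(2+|z|))^{1/d}$. We use \eqref{ito} for all $z\in\Z^d$ and all $\rho=2^l\rho_z$ with $l\ge0$. By \eqref{init}, $W_0\lesssim\rho^d$. The supremum in \eqref{ito} exceeds $y$ with probability at most $e^{-2\ep y}$. Hence, with probability at least $1-Ce^{-J}$, it is at most $(d+1)\rho^d/2\ep$ for all these $z$ and $\rho$. We work on this event.

Let $n_z(t)=\sum_i\varphi(X^{n,i}_t-z)$, where $\varphi\ge1_{[0,1)^d}$ is continuous with compact support. Then $n_z^2\lesssim W$. For a constant $A$ to be chosen, let $\tau$ be the first time at which $n_z(t)\ge Ae^{2At}\rho_z^2$ for some $z$. Fix $t\le\tau\wedge T$ and $z$, and choose $\rho=2^l\rho_z\in[e^{At}\rho_z,2e^{At}\rho_z)$.

If $\rho_Q\le2\rho_z$, then $N_Q(u)\le4Ae^{2A(u-t)}\rho^2$ for $u\le t$. The other cubes satisfy $2+|Q|\ge e^J(2+|z|)^2$. Their contribution to $\sum_Qw(Q)N_Q^3$ is at most
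\[
C(A,T)\sum_{2+|Q|\ge e^J}|Q|^{-\alpha}\big(\log(2+|Q|)\big)^{(\alpha+6)/d},
\]
which is at most $1$ when $J$ is large. Since $\int_0^tAe^{2A(u-t)}du\le1/2$, Gronwall's lemma in \eqref{ito} gives $W_t\lesssim\rho^d$, with a constant independent of $A$, $J$ and $n$. As $d\le4$, we obtain
\[
n_z(t)\le C_1e^{2At}\rho_z^{d/2}\le C_1e^{2At}\rho_z^2,
\]
where $C_1$ is independent of $A$. Choose $A=2C_1$. By continuity $\tau>T$, and the first of these two inequalities is the claim.
\end{proof}

\noindent\emph{Proof of Theorem \ref{t:3}.}
On the event in Proposition \ref{p:apriori}, a particle at $y$ has drift $O((J+\log(2+|y|))^{1/2})$. As in \eqref{mod}, we deduce
\[
|X^{n,i}_t-X^{n,i}_u|\le C\log(2+|x_i|)\,|t-u|^{1/4}\qquad(i\le n,\ \ t,u\le T),
\]
with a random $C$ that is tight in $n$. Hence the laws of $(\X^n,\B)$ are tight. The same bound and \eqref{init} show that the tails of the series $b_i(\X^n_t)$ are small, uniformly in $n$ and $t\le T$, with high probability. So any limit point $(\X,\B)$ is a solution with data $(\x,\B)$.

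The limit inherits the H\"older bound and the bound $N_Q\le C(\log(2+|Q|))^{1/2}$, with an a.s.\ finite $C$. Thus \As{LOG} holds. Condition \As{EXP} holds with $\Omega_R$ the event that $K_{z,\ell^M}(\X_t)\le\ell^{2/3}$ for all $z\in S_R$ and $t\le T$. Theorem \ref{t:1} completes the proof.\qed

\section{Tail triviality does not imply uniqueness: Proof of Theorem \ref{t:4}.}\label{s:7}
We add to a stationary solution a deterministic signal that enters from infinity at time $0$ and is invisible to \As{AC} at every later time. The signal is the density of the explosion time of a birth and death chain. Null solutions of this kind are classical for the heat equation; see \cite{CK}.

\subsection{A null solution.}
Put $c_0=0$ and $c_i=2^i$ for $i\ge1$. On sequences $(u_i)_{i\ge1}$ define the symmetric tridiagonal matrix
\[
(\cA u)_i=c_i(u_i-u_{i+1})+c_{i-1}(u_i-u_{i-1}).
\]
The operator $\mathsf C=\sum_{k\ge1}2^{-k}\,1_{[1,k]}\otimes1_{[1,k]}$ on $\ell^2(\N)$ is nonnegative and of trace class. If $u=\mathsf Cf$, then $c_i(u_i-u_{i+1})=\sum_{j\le i}f_j$, and so $\cA u=f$. Hence $\mathsf C$ is injective, and $\mathsf L=\mathsf C^{-1}$ is positive and self-adjoint and agrees with $\cA$ on its domain. By self-adjointness this domain contains every finitely supported sequence.

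Let $g_i=\sum_{k\ge i}k2^{-k}$. Then $g\in\ell^2$, $\cA g\equiv1$ and $\cA^2g=0$. With $e_i$ the $i$-th unit vector, define
\[
h_i(t)=(e^{-t\mathsf L}g,\cA^2e_i)_{\ell^2}\qquad(t\ge0).
\]
Each $h_i$ is $C^1$ on $[0,\infty)$, and
\begin{equation}\label{null}
h_i'=-(\cA h)_i,\qquad h_i(0)=(\cA^2g)_i=0 .
\end{equation}
For $t>0$ we have $h(t)=\mathsf L^2e^{-t\mathsf L}g$. This vector is nonzero and lies in $\mathsf C\ell^2$.

Let $U$ be the stationary Ornstein--Uhlenbeck process $dU=dW-\mathsf LU\,dt$, where $W$ is a cylindrical Brownian motion on $\ell^2$; see \cite[Chapter 5]{DZ}. It is reversible, it is a function of $U_0$ and $W$, and its coordinates satisfy
\begin{equation}\label{OU}
dU^i_t=dW^i_t-(\cA U_t)_i\,dt .
\end{equation}
Its stationary law is $N(0,\mathsf C/2)$. This is the law of $(\sum_{k\ge i}2^{-(k+1)/2}\xi_k)_{i\ge1}$, where the $\xi_k$ are independent standard Gaussians. By \eqref{null}, $U+h$ solves \eqref{OU} with the same $U_0$ and $W$.

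\subsection{The particle system.}
Let $\Sigma_i=(i-1,i)\times\R$ for $i\ge1$. As state space we take the configurations with exactly one point in each $\Sigma_i$ and no other points, labeled by the strips. Put $\Phi(x)=-\log|\sin\pi x_1|$. Put $\Psi(x,y)=2^{i-1}(x_2-y_2)^2$ if one of $x,y$ lies in $\Sigma_i$ and the other in $\Sigma_{i+1}$, and $\Psi(x,y)=0$ otherwise. Consider
\[
dX^i_t=dB^i_t-\nabla\Phi(X^i_t)\,dt-\sum_{j\ne i}\nabla_x\Psi(X^i_t,X^j_t)\,dt ,
\]
which is equation (1.1) of \cite{OT} with $\beta=2$.

The second coordinates satisfy \eqref{OU}. The first coordinates satisfy the independent equations $dV^i=d\widetilde W^i+\pi\cot(\pi V^i)\,dt$. Each of these has a unique strong solution in $(i-1,i)$, which never reaches the endpoints and is reversible with density $2\sin^2\pi x$. Take the $V^i$ stationary and independent of $(U_0,W)$. Define
\[
X^i=(V^i,U^i),\qquad\widetilde X^i=(V^i,U^i+h_i),
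\]
and let $\mu$ be the law of $\XX_0$.

\medskip\noindent\emph{Proof of Theorem \ref{t:4}.}
The processes $\X$ and $\widetilde\X$ are strong solutions with the same initial value and the same Brownian motion $B^i=(\widetilde W^i,W^i)$. Their drifts are integrable on $[0,T]\times\Omega$. They differ at every $t>0$, and $\X$ is stationary and reversible. It remains to check the five conditions.

\As{TT}: Changing finitely many of the independent variables $(V^k_0,\xi_k)$ moves only finitely many particles, and so does not affect a tail event. Kolmogorov's zero--one law applies.

\As{AC}: The law of $\XX_t$ is $\mu$. For $t>0$ the vector $h(t)\in\mathsf C\ell^2$ lies in the Cameron--Martin space $\mathsf C^{1/2}\ell^2$. Hence the law of $\widetilde\XX_t$ is equivalent to $\mu$.

\As{IFC}: The equation for the first $m$ particles consists of $m$ one-dimensional equations as above and of an $m$-dimensional linear equation with additive noise. The other particles enter only through a continuous forcing term, namely $2^m$ times the second coordinate of particle $m+1$. So there is a unique solution, and it is a non-anticipating function of the inputs.

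\As{SIN} and \As{NBJ}: Particle $i$ has a continuous path and stays in $\Sigma_i$.

This proves (1). For (2), toss an independent fair coin at time $0$, and follow $\X$ or $\widetilde\X$ according to the outcome. The four conditions still hold, but the result is not a function of $(\X_0,\B)$.\qed

\begin{remark}
The example locates the difficulty in the proof in \cite{OT}. We have $\int_0^1h_i\,dt=1-(\mathsf Le^{-\mathsf L}g)_i\to1$, while $\int_0^1U^i_t\,dt\to0$ a.s. So the limit as $i\to\infty$ of the time average over $[0,1]$ of the second coordinate is $0$ for $\X$ and $1$ for $\widetilde\X$. This limit is a tail function of the labeled \emph{path}, and \As{AC} and \As{TT} do not determine it. What fails is the passage from finitely many times to whole paths in the proof of the second tail theorem \cite[Section 5.3]{OT}.
\end{remark}

\begin{thebibliography}{99}\small
\bibitem{AL} T.~Assiotis, F.~Li, Infinite-dimensional Dyson Brownian motion(s), arXiv:2609.26386.
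\bibitem{CM} R.~Carmona, S.~Molchanov, Parabolic Anderson problem and intermittency, Mem. Amer. Math. Soc. 108 (1994).
\bibitem{CK} S.-Y.~Chung, D.~Kim, An example of nonuniqueness of the Cauchy problem for the heat equation, Comm. Partial Differential Equations 19 (1994).
\bibitem{DZ} G.~Da Prato, J.~Zabczyk, Stochastic Equations in Infinite Dimensions, Cambridge Univ. Press, 1992.
\bibitem{Da} A.~M.~Davie, Uniqueness of solutions of stochastic differential equations, Int. Math. Res. Not. (2007).
\bibitem{Fr} J.~Fritz, Gradient dynamics of infinite point systems, Ann. Probab. 15 (1987).
\bibitem{FD} J.~Fritz, R.~L.~Dobrushin, Non-equilibrium dynamics of two-dimensional infinite particle systems with a singular interaction, Comm. Math. Phys. 57 (1977).
\bibitem{KOT} Y.~Kawamoto, H.~Osada, H.~Tanemura, Infinite-dimensional stochastic differential equations and tail $\sigma$-fields II: the IFC condition, J. Math. Soc. Japan 74 (2022).
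\bibitem{Lf} O.~E.~Lanford, The classical mechanics of one-dimensional systems of infinitely many particles I, Comm. Math. Phys. 9 (1968).
\bibitem{La} R.~Lang, Unendlich-dimensionale Wienerprozesse mit Wechselwirkung I, II, Z. Wahrsch. Verw. Gebiete 38, 39 (1977).
\bibitem{LZ} T.~Lyons, W.~Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result, Ast\'erisque 157--158 (1988).
\bibitem{Mo} C.~Morawetz, Time decay for the nonlinear Klein--Gordon equation, Proc. Roy. Soc. A 306 (1968).
\bibitem{O} H.~Osada, Infinite-dimensional stochastic differential equations related to random matrices, Probab. Theory Related Fields 153 (2012).
\bibitem{OO} H.~Osada, S.~Osada, Infinite-dimensional stochastic differential equations for Coulomb random point fields, arXiv:2508.21658.
\bibitem{OT} H.~Osada, H.~Tanemura, Infinite-dimensional stochastic differential equations and tail $\sigma$-fields, Probab. Theory Related Fields 177 (2020), 1137--1242. We use the numbering of arXiv:1412.8674.
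\bibitem{SO} S.~Osada, Logarithmic derivatives, conditional densities, and fully labeled ISDEs, arXiv:2612.04987.
\bibitem{Ru} D.~Ruelle, Superstable interactions in classical statistical mechanics, Comm. Math. Phys. 18 (1970), 127--159.
\bibitem{Sh} T.~Shiga, A remark on infinite-dimensional Wiener processes with interactions, Z. Wahrsch. Verw. Gebiete 47 (1979).
\bibitem{T1} H.~Tanemura, A system of infinitely many mutually reflecting Brownian balls in $\R^d$, Probab. Theory Related Fields 104 (1996).
\bibitem{T2} H.~Tanemura, Infinite particle systems with hard-core and long-range interaction, arXiv:2112.11009.
\bibitem{Ts} L.-C.~Tsai, Infinite dimensional stochastic differential equations for Dyson's model, Probab. Theory Related Fields 166 (2016).
\bibitem{YW} T.~Yamada, S.~Watanabe, On the uniqueness of solutions of stochastic differential equations, J. Math. Kyoto Univ. 11 (1971).
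\end{thebibliography}
\end{document}
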